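\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\wt}{\widetilde}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BF}{\mathbb F}\nc{\BG}{\mathbb G}
\nc{\BT}{\mathbb T}\nc{\BZ}{\mathbb Z}
\nc{\Ql}{\ol{\mathbb Q}_\ell}
\nc{\CA}{\mathcal A}\nc{\CC}{\mathcal C}\nc{\CK}{\mathcal K}\nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P}\nc{\CS}{\mathcal S}\nc{\CW}{\mathcal W}\nc{\CX}{\mathcal X}
\nc{\CY}{\mathcal Y}\nc{\CZ}{\mathcal Z}
\nc{\fb}{\mathfrak b}\nc{\fg}{\mathfrak g}\nc{\fm}{\mathfrak m}\nc{\fn}{\mathfrak n}
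\nc{\bG}{\mathbf G}\nc{\bK}{\mathbf K}\nc{\bT}{\mathbf T}\nc{\bW}{\mathbf W}
\nc{\bg}{\mathbf g}
\nc{\cG}{\check G}\nc{\cg}{\check{\mathfrak g}}
\nc{\Ad}{\on{Ad}}\nc{\Tr}{\on{Tr}}\nc{\Nm}{\on{Nm}}\nc{\Frob}{\on{Frob}}
\nc{\Gal}{\on{Gal}}\nc{\Hom}{\on{Hom}}\nc{\Spec}{\on{Spec}}
\nc{\mult}{\on{mult}}\nc{\ex}{\mathsf{ex}}\nc{\Sh}{\on{Sh}}\nc{\red}{\on{red}}

\begin{document}

\title[Multiplicity one for generic cusp forms]{Multiplicity one for generic cusp forms over function fields, with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split semi-simple group over a global function field whose characteristic does not divide the order of the Weyl group. We prove that a Langlands parameter with Zariski dense image, ramified in an arbitrary way, is attached to exactly one cuspidal representation that is generic at every place, and that this representation occurs exactly once.

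\medskip

The proof is a reduction to the unramified case. Finite local monodromy is removed by a comparison of trace formulas that requires no stabilization. Unipotent local monodromy is removed by congruences.
\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is the question?}

\sssec{}

Let $F$ be a global field of characteristic $p$, with field of constants $\BF_q$, ring of ad\`eles $\BA$ and absolute Galois group $\Gamma_F$. Let $G$ be a split semi-simple group over $\BF_q$, with Weyl group $W$ and dual group $\cG$.

\medskip

V.~Lafforgue \cite{VLaf} has decomposed the space of cusp forms of all levels as a sum of representations of $G(\BA)$,
\begin{equation} \label{e:Laf}
\CA_{\on{cusp}}=\underset{\sigma}\oplus\, \CA(\sigma),
\end{equation}
indexed by conjugacy classes of parameters $\sigma:\Gamma_F\to \cG(\Ql)$. To turn \eqref{e:Laf} into a correspondence, one has to know how large $\CA(\sigma)$ is.

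\sssec{}

For everywhere unramified forms the answer comes from geometry. Gaitsgory and Raskin \cite{GR} have constructed an isomorphism
\begin{equation} \label{e:GR}
\mathsf{Funct}_c(\on{Bun}_G(\BF_q),\Ql)\simeq \Gamma({}'\!\on{LS}^{\on{arithm}}_{\cG},\omega),
\end{equation}
where ${}'\!\on{LS}^{\on{arithm}}_{\cG}$ is a union of connected components of the stack of Weil local systems. By \cite{OAI1} it is the entire stack. Hence every irreducible unramified parameter contributes one line.

\medskip

In \cite{GLR}, Gaitsgory, Lafforgue and Raskin show that the vacuum Poincar\'e function corresponds under \eqref{e:GR} to the constant function $1$, and they relate these lines to generic cusp forms. Their Ramanujan-Arthur and rationality conjectures are the subject of \cite{UAR}, \cite{OAI2} and \cite{OAI3}. Of these, \cite{OAI2} allows ramification. It constrains the Hecke eigenvalues that occur, but does not count the forms that have them.

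\sssec{}

With ramification, no analog of \eqref{e:GR} is available for a general $G$. The expected answer is that of Langlands, Shahidi and Arthur: for $\sigma$ irreducible, $\CA(\sigma)$ is built out of a packet with exactly one generic member, and this member occurs once.

\medskip

Let $N\subset G$ be a maximal unipotent subgroup, and fix a non-degenerate character $\psi$ of $N(F)\backslash N(\BA)$. We call an irreducible representation $\pi=\otimes_v\, \pi_v$ \emph{generic} if every $\pi_v$ has a $\psi_v$-Whittaker model. Set
$$\mult(\sigma):=\underset{\pi \text{ generic}}\Sigma\, \dim \Hom_{G(\BA)}(\pi,\CA(\sigma)).$$
The prediction is that $\mult(\sigma)=1$.

\medskip

For $GL_n$ this is the combination of the multiplicity one theorems of Shalika and Piatetski-Shapiro with \cite{LLaf}. These multiplicity one theorems rest on the expansion of a cusp form in terms of its Whittaker coefficients, which is special to $GL_n$.

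\ssec{What do we prove?}

\sssec{}

We will say that $\sigma$ is \emph{full} if its image is Zariski dense in $\cG$. Here is our result:

\begin{thm} \label{t:main}
Assume that $p$ does not divide $|W|$. Then $\mult(\sigma)=1$ for every full parameter $\sigma$.
\end{thm}

No condition is imposed on the ramification of $\sigma$. It can be wild of any depth, and the local monodromy operators can be arbitrary.

\sssec{}

A full parameter is determined by its Frobenius conjugacy classes. Hence, we obtain:

\begin{cor} \label{c:main}
Assume that $p$ does not divide $|W|$.

\smallskip

\noindent{\em(a)} Let $\pi,\pi'\subset \CA_{\on{cusp}}$ be irreducible generic subrepresentations such that $\pi_v\simeq \pi'_v$ for almost all $v$. If $\pi$ has a full parameter, then $\pi=\pi'$ as subspaces.

\smallskip

\noindent{\em(b)} Lafforgue's construction is a bijection between generic cuspidal representations with a full parameter and conjugacy classes of full parameters.
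\end{cor}

\begin{rem}
The main content of Theorem \ref{t:main} is the inequality $\mult(\sigma)\leq 1$. Its proof does not use the preprint \cite{OAI1}, which enters only to exclude the value $0$.

\medskip

We do not treat irreducible parameters that are not full. For these, Corollary \ref{c:main}(a) should not be expected as stated, see \cite{Bl} for $SL_n$. We also do not compute the multiplicities of the non-generic members of the packet, and we do not prove that the global Whittaker integral is non-zero on the generic one.
\end{rem}

\ssec{The method and its antecedents}

\sssec{}

The idea of propagating unramified multiplicity one down a tower of cyclic extensions is due to Beuzart-Plessis, Harris and Thorne \cite{BHT}; see also the sketch in \cite{Ha}. They apply it to specially constructed global parameters, in order to prove that local $L$-packets are non-empty. They also introduce the use of Rodier's compact subgroups \cite{Rod} in the steps of degree prime to $p$.

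\medskip

Their argument assumes the stabilization of the twisted trace formula over function fields. Moreover, base change alone can only reach parameters with finite local monodromy. We add three ingredients.

\sssec{}

The first is a comparison of trace formulas that \emph{needs no stabilization}. Suppose that a cyclic extension $E/F$ embeds into a cyclic extension of sufficiently divisible degree. We show that the norm correspondence can then be refined from stable classes to rational classes, compatibly at all places. The two geometric sides become equal term by term.

\medskip

At the unramified places we use Kottwitz's argument \cite{Ko}, and we remove the singular terms by means of Flicker's regular functions \cite{Fl}.

\sssec{}

The second is the fact that Rodier's idempotents match exactly in \emph{wildly ramified} extensions as well, provided that they are built from a self-dual normal basis.

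\sssec{}

The third concerns \emph{unipotent monodromy}. We use Taylor's congruence between trivial and non-trivial tame types \cite{Ta}, expressed in terms of cycles as in \cite{Sh} and \cite{Yao}. We compute these cycles for all standard parahoric levels. The generic multiplicity is an alternating sum over the levels, and Springer theory shows that this sum equals $1$.

\ssec{Plan of the paper}

Sect. \ref{s:prel} collects the results that we quote, and proves two preliminary statements. Sect. \ref{s:Rodier} is local, and deals with Rodier's idempotents. In Sect. \ref{s:BC} we compare the trace formulas, and settle the case of finite local monodromy. Sect. \ref{s:unip} treats unipotent monodromy and completes the proof.

\ssec{Conventions and notation}

\sssec{}

We write $n:=|W|$ and assume throughout that $p\nmid n$. In particular, $p$ is odd and is very good for $G$. We fix a pinning of $G$, with maximal torus $T$ and opposite Borel subgroups $B=TN$ and $B^-$.

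\medskip

For a place $v$, we denote by $O_v\subset F_v$ the ring of integers, by $\varpi$ a uniformizer and by $q_v$ the cardinality of the residue field.

\sssec{}

We fix an isomorphism $\Ql\simeq \BC$. A \emph{parameter} is a continuous homomorphism $\Gamma_F\to \cG(\Ql)$, unramified almost everywhere, whose image has a reductive Zariski closure. Its restriction to a finite separable extension $E$ is denoted $\sigma_E$. If $\sigma$ is full, then so is $\sigma_E$.

\medskip

An element of a reductive group is \emph{strongly regular} if its centralizer is a maximal torus.

\section{Preliminaries on full parameters} \label{s:prel}

In this section we recall what is known about $\CA(\sigma)$. We then show that it can be separated from Eisenstein series, and we identify the generic local representations with an unramified parameter.

\ssec{Recollections} \label{ss:recall}

\sssec{} \label{sss:LG}

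If $\CA(\sigma)$ has non-zero $G(O_v)$-invariants, then $\sigma$ is unramified at $v$ and $\sigma(\Frob_v)$ gives their Satake parameter \cite{VLaf}.

\medskip

Genestier and Lafforgue \cite{GeLa} attach a semi-simple parameter to every irreducible representation of a reductive group over $F_v$. This is compatible with class field theory, with parabolic induction, and with restriction along homomorphisms with normal image. For $\pi\subset \CA(\sigma)$, the parameter of $\pi_v$ is the semi-simplification of the restriction of $\sigma$ to the Weil group of $F_v$.

\sssec{} \label{sss:full}

Let $\sigma$ be full. The following is proved in \cite[Sect. 6]{BHKT}:

\begin{itemize}

\item A parameter with the same semi-simple Frobenius classes as $\sigma$ at a set of places of density one is conjugate to $\sigma$;

\item $\sigma$ belongs to a compatible system of full parameters. If $\cG$ is simply connected, then for infinitely many $\ell$ some member of this system has image $\cG(\BZ_\ell)$.

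\end{itemize}

By the first property, $\CA(\sigma)$ is a joint eigenspace of the Hecke operators at almost all places. In particular, we are free to replace $\sigma$ by another member of its compatible system.

\sssec{} \label{sss:pure}

For $\sigma$ full, the local system $\Ad(\sigma)$ is pure of weight $0$ by \cite{LLaf}. Its local Weil-Deligne representations are pure by \cite[1.8.4]{De}. Hence $H^2(F_v,\Ad(\sigma))=0$ for all $v$, and $\sigma$ is tempered at every place where inertia has finite image.

\medskip

By the Casselman-Shalika formula, a tempered spherical representation is generic with respect to an unramified character, and its Whittaker functional is non-zero on the spherical vector. Combining this with the uniqueness of local Whittaker models, we obtain
\begin{equation} \label{e:mult}
\mult(\sigma)=\dim \CA(\sigma)_{N(\BA),\psi}=\underset{S}{\sup}\, \dim \left(\CA(\sigma)^{G(O^S)}\right)_{N(F_S),\psi}.
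\end{equation}
Here the subscripts denote coinvariants, $S$ runs over the finite sets of places outside which $\sigma$ and $\psi$ are unramified, and $O^S=\prod_{v\notin S}O_v$.

\sssec{}

An irreducible parameter is an isolated reduced point of the stack of Weil local systems \cite[Theorem 24.1.6]{AGKRRV}, and \eqref{e:GR} is compatible with Hecke operators. Thus, \cite{GR} and \cite{OAI1} give, respectively, the two parts of the following statement.

\begin{thm} \label{t:unram}
Let $\sigma$ be full and everywhere unramified. Then the space of everywhere unramified vectors in $\CA(\sigma)$

\smallskip

\noindent{\em(a)} has dimension at most $1$;

\smallskip

\noindent{\em(b)} is non-zero.
\end{thm}

\sssec{} \label{sss:twist}

Let $\pi_1(G)$ be the quotient of $X_*(T)$ by the coroot lattice; it is dual to $Z(\cG)$. There is a natural homomorphism $G(\BA)\to \pi_1(G)\otimes \BA^\times$. Hence every $\eta:\Gamma_F\to Z(\cG)$ gives a character $\omega_\eta$ of $G(\BA)$, trivial on $G(F)$ and on $N(\BA)$. Its order divides $n$.

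\medskip

For $\sigma$ full, the parameters $\sigma\otimes \eta$ are pairwise non-conjugate, since the centralizer of the image of any open subgroup is $Z(\cG)$. Comparing Satake parameters, we obtain
$$\CA(\sigma\otimes \eta)=\omega_\eta\cdot \CA(\sigma).$$

\ssec{Separation from Eisenstein series}

\sssec{}

Let $U\subset G(\BA)$ be an open compact subgroup, and $\wt E/F$ a finite Galois extension. Let $\Sigma$ consist of almost all places that split completely in $\wt E$, with $U$ containing $G(O_v)$ for $v\in \Sigma$.

\medskip

Let $A$ be either $\Ql$ or the ring of integers in a finite extension of $\mathbb Q_\ell(q^{1/2})$. Let $\BT$ be the tensor product over $v\in \Sigma$ of the spherical Hecke algebras with coefficients in $A$. The following is a function field version of a device from \cite{LV}.

\begin{lem} \label{l:Eis}
Let $\fm\subset \BT$ be the maximal ideal attached to a continuous homomorphism $\Gamma_F\to \cG(\BT/\fm)$. Assume that $\cg$ has no trivial constituent as a representation of $\Gamma_{\wt E}$. Then there exists $h\in \BT-\fm$ that annihilates all pseudo-Eisenstein series of level $U$ attached to proper parabolics. In particular, $h$ sends every compactly supported function on $G(F)\backslash G(\BA)/U$ to a cusp form.
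\end{lem}

\begin{proof}

Up to unramified twists, only finitely many cuspidal representations of proper Levi subgroups $M$ contribute at level $U$. We can take each to have a central character of finite order, and hence a parameter $\sigma_M$.

\medskip

By the Mellin transform, $\BT$ acts on the corresponding pseudo-Eisenstein series through its image under
$$\BT\to D:=A'[Z(\check M)^0].$$
Here $A'$ is finite over $A$, and the map is evaluation at the Satake parameters $\sigma_M(\Frob_v)\cdot z^{\deg v}$. The ring $D$ is finite over $\BT$, as it is already finite over the Hecke algebra at one place.

\medskip

A maximal ideal of $D$ above $\fm$ would give an $\check M$-valued representation with the prescribed characteristic polynomials on $\cg$ at the places of $\Sigma$. Since $\check M$ fixes a non-zero vector in $\cg$, this is impossible by the theorems of Chebotarev and Brauer-Nesbitt. Hence $\fm D=D$, and by Nakayama's lemma some element of $\BT-\fm$ annihilates $D$. Take the product of these elements.

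\end{proof}

\ssec{Generic representations with an unramified parameter}

\sssec{}

Theorem \ref{t:unram} does not rule out \emph{ramified} forms with an unramified parameter. For generic forms this is done by the following assertion.

\begin{prop} \label{p:Iw}
Assume that $q_v>5$. An irreducible generic representation of $G(F_v)$ whose semi-simple parameter is unramified has non-zero Iwahori-invariant vectors.
\end{prop}

\sssec{}

Let $H\neq 1$ be a split semi-simple group over $F_v$, whose Weyl group has order prime to $p$. We will use three facts:

\begin{enumerate}

\item Every supercuspidal representation of $H(F_v)$ is compactly induced from an open compact subgroup \cite{Fi}.

\item The parameter of a representation of depth zero is tame \cite{Et}; see also \cite{CF}.

\item The parameter of a supercuspidal representation can be completed to a pure Weil-Deligne parameter. If the monodromy operator of the latter is zero, $q_v>5$, and the representation is compactly induced, then the parameter is ramified \cite[Theorem 1.2 and Sect. 3]{GHS}.

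\end{enumerate}

\sssec{Proof of Proposition \ref{p:Iw}}

The cuspidal support of our representation is generic and has an unramified parameter. If it lives on $T$, it is an unramified character and we are done. Otherwise, we restrict to the simply connected cover $H$ of the derived group of the Levi. We obtain a generic supercuspidal representation $\tau$ of $H(k(\!(t)\!))$ whose parameter is unramified; let $s$ be its value on Frobenius. We will derive a contradiction. In this proof $N$ refers to $H$.

\medskip

By (1), $\tau$ is induced from a representation $\rho$ of a parahoric subgroup $H_x$. By Mackey's formula and the Iwasawa decomposition, we can assume that $x$ lies in the standard apartment, and that $\rho$ contains the restriction $\psi_x$ to $N\cap H_x$ of a non-degenerate character.

\medskip

We now work over $F_0=k(t)$, with ad\`eles $\BA_0$. Let $U\subset H(\BA_0)$ be $H_x$ at $0$, the pro-unipotent radical of the opposite parahoric at $\infty$, and hyperspecial elsewhere. Thus, the root subgroup of $\beta$ with coefficient $t^i$ lies in $U_0$ if $i+\beta(x)\geq 0$, and in $U_\infty$ if $i+\beta(x)<0$. By the Birkhoff decomposition, $H(F_0)\cap U=1$. Working root by root, we also see that
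$$N(\BA_0)\cap U\to N(F_0)\backslash N(\BA_0)$$
is a bijection. In particular, $\psi_x$ defines a character of $N(F_0)\backslash N(\BA_0)$.

\medskip

A matrix coefficient of $\rho$ defines an automorphic function supported on $H(F_0)\cdot U$. It is $\tau$-isotypic at $0$, and hence cuspidal. For a suitable matrix coefficient, its integral against the above character is non-zero. By cuspidality, this character is non-degenerate. So there is a cuspidal representation $\Pi$, generic at all places, with $\Pi_0=\tau$, with $\Pi_\infty$ of depth zero, and spherical elsewhere.

\medskip

The parameter of $\Pi$ is a semi-simple local system on $\BG_m$. It is unipotent at $0$, and tame at $\infty$ by (2). Hence it is geometrically trivial, and the Satake parameter of $\Pi$ at $t=1$ equals $s$. Since the spherical representation $\Pi_1$ is generic, $|k|$ is not an eigenvalue of $\Ad(s)$, see \cite{BaMo}. Therefore the monodromy operator in (3) is zero, and the parameter of $\tau$ is ramified. This is a contradiction.

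\qed[Proposition \ref{p:Iw}]

\section{Rodier idempotents and the norm map} \label{s:Rodier}

In this section we construct idempotents that compute Whittaker coinvariants, and show that they are compatible with the norm map.

\medskip

We fix a cyclic extension $E/F$ of prime degree $d$, a generator $\theta$ of its Galois group, and a place $v$. Write $K=F_v$, $O=O_v$ and $R=E\otimes_F K$. For $\delta\in G(R)$ set
$$\Nm(\delta):=\delta\cdot\theta(\delta)\cdots \theta^{d-1}(\delta).$$

\ssec{The subgroups}

\sssec{}

Let $\xi$ denote the sum of the simple root coordinates, both on $N$ and on $\fg$. Conjugating by an element of $T_{\on{ad}}(K)$, we can assume that $\psi_v=\psi_0\circ \xi$, where the character $\psi_0$ of $K$ is trivial on $O$ but not on $\varpi^{-1}O$. On $N(R)$ we use the character $\psi':=\psi_0\circ \Tr\circ\, \xi$, where $\Tr=\Tr_{R/K}$.

\begin{lem} \label{l:lattices}
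There exist $\theta$-stable $O$-lattices $L_+,L_-\subset R$, dual to each other under the trace form, and an element $\alpha\in L_+\cap L_-$, such that
$$\Tr(\alpha)=1,\quad \Tr(\alpha^2)\in O,\quad L_\pm^\theta=O,\quad L_\pm=O\alpha\oplus (\theta-1)L_\pm.$$
\end{lem}

\begin{proof}

If $d\neq p$, take the ring of integers of $R$, the inverse different, and $\alpha=1/d$.

\medskip

If $d=p$, write $E=F(y)$ with $y^p-y=a$ and $\theta(y)=y+1$, and set $\alpha:=-a/y$. Evaluate the identity
$$\underset{i\in \BF_p}\Sigma\, \frac{1}{Y-y-i}=\frac{-1}{Y^p-Y-a}$$
and its derivative at $Y=0$. This gives $\Tr(\alpha)=\Tr(\alpha^2)=1$. For $i\neq 0$ we have
$$\alpha\cdot \theta^i(\alpha)=\frac{a^2}{i}\left(\frac{1}{y}-\frac{1}{y+i}\right),$$
which has trace $0$. So the elements $\theta^i(\alpha)$ form an orthonormal basis of $R$. Let $L_+=L_-$ be their span over $O$.

\end{proof}

\sssec{}

Since $p$ is very good, the simply connected cover of $G$ is \'etale and has a representation with a non-degenerate trace form \cite{BR}. The orthogonal projection of $g-1$ to $\fg$ is then an $\Ad$-equivariant map, with differential at $1$ equal to the identity. Let $\ex$ be the inverse of the induced isomorphism between the formal neighborhoods of $1\in G$ and $0\in \fg$. It is defined over $\BF_q$.

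\medskip

We have
\begin{equation} \label{e:law}
\ex(X)\cdot \ex(Y)=\ex(X+Y+Q(X,Y)+\text{terms of degree} \geq 3),
\end{equation}
where $Q$ is bilinear and $\Ad$-equivariant. By equivariance under the cocharacter $\check\rho$, the map $\ex$ sends $\fn$ to $N$ and $\fb^-$ to $B^-$, and $\xi\circ \ex=\xi$ on $\fn$.

\sssec{}

Consider the lattice
$$\Lambda:=(\fn\otimes L_+)\oplus (\fb^-\otimes L_-)\subset \fg(R).$$
From now on $m$ is a sufficiently large integer; how large depends only on the above choices. Set
$$H'_m:=\ex(\varpi^m\Lambda),\qquad \kappa'_m(\ex(X)):=\psi_0(\varpi^{-2m}\Tr(\xi(X))).$$

By \eqref{e:law}, $H'_m$ is a $\theta$-stable open pro-$p$ subgroup of $G(R)$, equal to the product of its intersections with $N(R)$ and $B^-(R)$.

\medskip

The form $\xi\circ Q$ pairs only root spaces whose heights add up to $1$. One of them lies in $\fn$ and the other in $\fb^-$, so $\Tr(\xi(Q(\Lambda,\Lambda)))\subset O$. Hence $\kappa'_m$ is a character.

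\medskip

The same construction with $R=K$ and $L_\pm=O$ gives a subgroup $H_m=(H'_m)^\theta$ of $G(K)$ and a character $\kappa_m$.

\sssec{}

Conjugate $(H'_m,\kappa'_m)$ by $t_m:=\check\rho(\varpi^{-2m})\in T(K)$. We obtain a subgroup of the form $N_m\cdot B^-_m$, with a character that equals $\psi'$ on $N_m$ and is trivial on $B^-_m$. As $m$ grows, $N_m$ increases to $N(R)$ and $B^-_m$ decreases to $1$.

\medskip

Let $\varepsilon'_m$ be the corresponding idempotent in the Hecke algebra of $G(R)$, and let $\varepsilon_m$ be its counterpart for $G(K)$.

\ssec{Whittaker coinvariants}

The next assertion is a variant of Rodier's theorem \cite{Rod}. It applies equally to $\varepsilon_m$.

\begin{prop} \label{p:Rodier}
For every smooth representation $V$ of $G(R)$, the maps $\varepsilon'_mV\to V_{N(R),\psi'}$ are injective. Their images increase with $m$ and exhaust the target.
\end{prop}

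\begin{proof}

A vector in $\varepsilon'_mV$ is fixed by $B^-_{m+1}$, so $\varepsilon'_{m+1}$ acts on it as the $\psi'$-averaging over $N_{m+1}$. Every vector of $V$ is fixed by some $B_m^-$. Hence $V_{N(R),\psi'}$ is the colimit of the spaces $\varepsilon'_mV$ along the maps $\varepsilon'_{m+1}$.

\medskip

It remains to show that these maps are injective. We claim that $\varepsilon'_m\cdot u\cdot \varepsilon'_m=0$ for $u\in N_{m+1}-N_m$. This will give
$$\varepsilon'_m\varepsilon'_{m+1}\varepsilon'_m=[N_{m+1}:N_m]^{-1}\cdot \varepsilon'_m.$$

We have $t_m^{-1}ut_m=\ex(Y)$ with $Y\in \varpi^{m-C}(\fn\otimes L_+)$, where $C$ is independent of $m$. For $m$ large, this element normalizes $H'_m$, and multiplies $\kappa'_m$ by the character
$$\ex(X)\mapsto \psi_0(\varpi^{-2m}\Tr(\xi([Y,X]))).$$

The pairing $\xi([-,-])$ on $\fn\times \fb^-$ has no left kernel over $\BF_q$. Indeed, in very good characteristic the centralizer of a regular nilpotent element of $\fn^-$ lies in $\fn^-$. Since $L_+$ and $L_-$ are dual, the above character is trivial only if $Y\in \varpi^m(\fn\otimes L_+)$, i.e., only if $u\in N_m$.

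\end{proof}

\ssec{Twisted conjugacy classes}

Set
$$\CS_m:=\{\ex(\alpha X)\,|\, X\in \varpi^m\fg(O)\}\subset H'_m.$$
This set is stable under conjugation by $H_m$.

\begin{prop} \label{p:norm} \hfill

\smallskip

\noindent{\em(a)} The map $(\delta,k)\mapsto k^{-1}\delta\,\theta(k)$ is a bijection $\CS_m\overset{H_m}\times H'_m\to H'_m$.

\smallskip

\noindent{\em(b)} For $\delta\in \CS_m$, the elements $\theta^i(\delta)$ commute with each other. The map $\Nm$ is an $H_m$-equivariant bijection $\CS_m\to H_m$, and $\kappa_m(\Nm(\delta))=\kappa'_m(\delta)$.
\end{prop}

\begin{proof}

Choose a complement $\Lambda_0$ to $\Lambda^\theta=\fg(O)$ in $\Lambda$. Then $\ex(\varpi^m\Lambda_0)$ is a set of representatives for $H_m\backslash H'_m$. In the coordinates given by $\ex$, the map in (a) is a power series
$$\varpi^m\fg(O)\times \varpi^m\Lambda_0\to \varpi^m\Lambda,\qquad (X,Y)\mapsto \alpha X+(\theta-1)Y+\dots$$
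By Lemma \ref{l:lattices}, its linear part is an isomorphism of lattices. So for $m$ large it is a bijection, by the inverse function theorem.

\medskip

By equivariance, $\ex(\alpha X)$ fixes $\alpha X$ in the adjoint representation. Since $\alpha$ is invertible, it fixes $X$, and hence commutes with each $\ex(\theta^i(\alpha)X)$. Therefore $\Nm(\ex(\alpha X))$ is $\theta$-invariant. By \eqref{e:law} it equals
$$\ex\left(X+\frac{1-\Tr(\alpha^2)}{2}\cdot Q(X,X)+\text{terms of degree}\geq 3\right).$$
This gives the bijectivity. The coefficient of $Q$ lies in $O$, so both characters in (b) take the value $\psi_0(\varpi^{-2m}\xi(X))$.

\end{proof}

\section{Base change} \label{s:BC}

In this section we show that multiplicity one descends along a class of cyclic extensions. This class is large enough to remove any finite local monodromy.

\ssec{The statement}

\sssec{}

Let $E/F$ be a cyclic extension of prime degree $d$, given by $\chi:\Gamma_F\to \BZ/d$ with $\chi(\theta)=1$. We call it \emph{liftable} if $\chi$ lifts to a character
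$$\wt\chi:\Gamma_F\to \BZ/dn^2.$$
We use the same term for extensions of local fields. Over $E$, genericity refers to the composition of $\psi$ with the trace.

\begin{thm} \label{t:BC}
Let $E/F$ be liftable and let $\sigma$ be full. If $\mult(\sigma_E)\leq 1$, then $\mult(\sigma)=\mult(\sigma_E)$.
\end{thm}

The proof occupies Sects. \ref{ss:roots}--\ref{ss:compare}. We fix $\wt\chi$, and let $\wt E$ be the field that it cuts out.

\ssec{A canonical norm correspondence} \label{ss:roots}

\sssec{}

Let $K$ be either $F$ or one of its completions. For $j\in \{1,n,n^2\}$ set
$$\CW_j:=\{(s,i)\in \Gamma_K\times \BZ\,|\, \wt\chi(s)\equiv i \bmod dj\},\qquad z_j:=(1,dj).$$
This is a central extension of $\Gamma_K$ by the infinite cyclic group generated by $z_j$. It acts on $G(K^{\on{sep}})$ through $\Gamma_K$.

\sssec{}

Let $H$ be a torus over $K$, split by an extension of degree dividing $n$, and let $\gamma\in H(K)$. By a \emph{$j$-root} of $\gamma$ we will mean a cocycle
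$$r:\CW_j\to H(K^{\on{sep}}),\qquad r(z_j)=\gamma.$$

The obstruction $o_j\in H^2(K,H)$ to its existence is the image of the class of the extension $\CW_j$ under $z_j\mapsto \gamma$. If $o_j=0$, the cohomology classes of $j$-roots form a torsor under $H^1(K,H)$.

\medskip

For $j\in \{1,n\}$, the group $\CW_j$ is obtained from $\CW_{jn}$ by adjoining the central element $z_j$, subject to $z_j^n=z_{jn}$. Hence $o_j=n\cdot o_{jn}$. Moreover, a $jn$-root $r$ gives a $j$-root $r^\flat$, determined by
$$r^\flat|_{\CW_{jn}}=r^n.$$

\begin{lem} \label{l:roots} \hfill

\smallskip

\noindent{\em(a)} The class of the $1$-root $r^\flat$ does not depend on the $n$-root $r$.

\smallskip

\noindent{\em(b)} Let $K=F$. If $\gamma$ has an $n^2$-root at every place, then it has an $n$-root.
\end{lem}

\begin{proof}

For a split torus, $H^1$ vanishes and $H^2$ satisfies the Hasse principle. By restriction and corestriction, $n$ annihilates $H^1(K,H)$ and the locally trivial classes in $H^2(F,H)$.

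\end{proof}

We call the class in (a) the \emph{canonical root}.

\sssec{}

Consider the following two sets, both taken modulo the action of $G(K^{\on{sep}})$:

\begin{itemize}

\item The set $\CC_K$ of pairs $(b,\gamma)$, where $b:\Gamma_K\to G(K^{\on{sep}})$ is a cocycle and $\gamma$ is a strongly regular element fixed by the $b$-twisted Galois action;

\item The set $\CC'_K$ of cocycles $c:\CW_1\to G(K^{\on{sep}})$ such that $\gamma:=c(z_1)$ is strongly regular.

\end{itemize}

In both cases the twisted action makes the centralizer $T_\gamma$ into a torus over $K$, with $\gamma\in T_\gamma(K)$. The automorphism group of the object is $T_\gamma(K)$. The Galois group acts on the characters of $T_\gamma$ through $W$, so Lemma \ref{l:roots} applies.

\medskip

Given a $1$-root $r$ of $\gamma$ in $T_\gamma$, the formulas $c=r\cdot b$ and $b=r^{-1}\cdot c$ pass from one kind of object to the other. Taking $r$ canonical, we obtain a bijection
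$$\Sh:\{x\in \CC_K\,|\,\gamma \text{ has an $n$-root}\}\to \{c\in \CC'_K\,|\, \gamma \text{ has an $n$-root}\}.$$
It preserves the pair $(T_\gamma,\gamma)$ and commutes with passing from $F$ to $F_v$.

\sssec{}

The elements of $\CC_K$ with $b$ cohomologically trivial are the strongly regular conjugacy classes in $G(K)$.

\medskip

The elements of $\CC'_K$ that are cohomologically trivial on $\ker(\chi)\times \{0\}$ are the $\theta$-conjugacy classes of $\delta\in G(E\otimes_FK)$ with strongly regular norm. Indeed, if $E\otimes_FK$ is a field, the quotient of $\CW_1$ by this subgroup is $\BZ$, acting through $\theta$; we have $\delta=c(1)$ and $\gamma=\Nm(\delta)$. If $E\otimes_F K=K^d$, both sets identify with conjugacy classes in $G(K)$.

\medskip

We will call the elements of these two kinds \emph{effective}. Since $G$ is split, $H^1(-,G)$ has no non-trivial locally trivial classes over $F$ or $E$ (see \cite[Sect. 12]{VLaf}). So an element of $\CC_F$ or $\CC'_F$ is effective as soon as it is effective at every place.

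\ssec{Local matching}

\sssec{}

Let $f$ and $f'$ be smooth compactly supported measures on $G(F_v)$ and $G(E\otimes_F F_v)$. We regard their orbital and twisted orbital integrals as functions $\on{O}_x(f)$ on $\CC_{F_v}$ and $\on{TO}_c(f')$ on $\CC'_{F_v}$, equal to zero on non-effective elements. We use the same measure on $T_\gamma(F_v)$ for both.

\medskip

We say that $f$ and $f'$ \emph{match} if both functions are supported on elements for which $\gamma$ has an $n^2$-root, and
$$\on{O}_x(f)=\on{TO}_{\Sh(x)}(f').$$
Note that this is an identity of individual orbital integrals.

\begin{prop} \label{p:match}
The following pairs match:

\smallskip

\noindent{\em(a)} $f_1*\dots*f_d$ and $f_1\otimes\dots\otimes f_d$, if $v$ splits completely in $\wt E$;

\smallskip

\noindent{\em(b)} The units of the spherical Hecke algebras, if $v$ is unramified in $\wt E$;

\smallskip

\noindent{\em(c)} $\varepsilon_m$ and $\varepsilon'_m$, and also their absolute values, for any $v$.
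\end{prop}

\sssec{Proof of (a)}

Here $\CW_j=\Gamma_{F_v}\times dj\BZ$. Every $\gamma$ has roots that are trivial on $\Gamma_{F_v}$, and the canonical root is one of them. So $\Sh$ is the usual identification by the norm, and the equality is a change of variables.

\sssec{} \label{sss:sum}

For the other two cases we use the following remark. Let $U$ be an open compact subgroup, and let $f$ be the product of a class function $\phi$ on $U$ with the probability Haar measure. Then
$$\on{O}_x(f)=\underset{\gamma}\Sigma\, \frac{\phi(\gamma)}{\on{vol}(Z_U(\gamma))},$$
where $\gamma$ runs over the $U$-conjugacy classes in $U$ that map to $x$. The same holds in the twisted case.

\medskip

So it is enough to lift $\Sh$ to a bijection between the strongly regular classes in the two compact subgroups, preserving centralizers and the values of $\phi$.

\sssec{Proof of (b)}

Set $\bK:=G(O_v^{\on{ur}})$. Repeat the definitions of $\CC$ and $\CC'$ with $\Gamma_{F_v}$ replaced by $\widehat\BZ$ and $G(F_v^{\on{sep}})$ by $\bK$. By Lang's theorem, we obtain exactly the strongly regular classes, ordinary and twisted, in the two maximal compact subgroups.

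\medskip

Consider an object of either kind. The discrete $\widehat\BZ$-module $D:=T_\gamma(F^{\on{ur}}_v)\cap \bK$ depends only on the $\bK$-conjugacy class of $\gamma$. It contains a deep congruence subgroup $D_0$ of a smooth model of $T_\gamma$. The module $D_0$ is cohomologically trivial, again by Lang's theorem, and $D/D_0$ is torsion. Hence $H^2(\widehat\BZ,D)=0$.

\medskip

Therefore $\gamma$ has an $n^2$-root $r$ with values in $D$. Choose one for each $\bK$-conjugacy class. Multiplication by $(r^\flat)^\flat$ is the required bijection.

\sssec{Proof of (c)}

We can conjugate by $t_m$. Proposition \ref{p:norm} gives a bijection between twisted classes in $H'_m$ and classes in $H_m$, which preserves centralizers and the values of the characters. We have to show that it lifts $\Sh$.

\medskip

Let $\delta\in \CS_m$, and assume that $\gamma=\Nm(\delta)$ is strongly regular. The cocycle $c$ attached to $\delta$ is a $1$-root of $\gamma$. It takes values in the pro-$p$ subgroup of $T_\gamma$ generated by the elements $\theta^i(\delta)$, which is uniquely $n$-divisible. Hence
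$$r:=(c|_{\CW_{n^2}})^{1/n^2}$$
is an $n^2$-root, and $(r^\flat)^\flat=c$. Thus, $c$ is canonical.

\qed[Proposition \ref{p:match}]

\ssec{Proof of Theorem \ref{t:BC}} \label{ss:compare}

\sssec{}

Let $S$ be a finite set of places outside which $\sigma$, $\psi$ and $\wt E$ are unramified. We now let $\varepsilon_m$ and $\varepsilon'_m$ denote the products of the local idempotents over $v\in S$. Let
$$V_m\subset \varepsilon_m\CA(\sigma),\qquad V'_m\subset \varepsilon'_m\CA(\sigma_E)$$
be the subspaces of vectors that are spherical outside $S$. They are finite-dimensional, and $\theta$ acts on the second. We will prove that
\begin{equation} \label{e:key}
\dim(V_m)=\Tr(\theta,V'_m).
\end{equation}

This implies the theorem. Indeed, by Proposition \ref{p:Rodier} and \eqref{e:mult}, the numbers $\mult(\sigma)$ and $\mult(\sigma_E)$ are the suprema of $\dim(V_m)$ and $\dim(V'_m)$ over $S$ and $m$. If $\dim(V'_m)=0$, then $V_m=0$. If $\dim(V'_m)=1$, then $\dim(V_m)$ is a root of unity, and so equals $1$.

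\sssec{The test functions}

Since $\sigma_{\wt E}$ is full, there is a place $v_*\notin S$, split completely in $\wt E$, for which $s:=\sigma(\Frob_{v_*})$ is strongly regular. As $s$ is also tempered, the unramified principal series $\pi_*$ with parameter $s$ is irreducible.

\medskip

Let $I\subset G(F_{v_*})$ be the Iwahori subgroup and $\varepsilon_I$ its idempotent. For a strictly dominant coweight $\nu$, let $f_\nu$ be the double coset operator $[I\nu(\varpi)I]$. We recall two standard properties (cf. \cite{Fl}):

\begin{itemize}

\item Every element of $I\nu(\varpi)I$ is conjugate to an element of $\nu(\varpi)T(O_{v_*})$, and hence is strongly regular;

\item $\Tr(f_\nu,\pi_*)$ is a non-zero multiple of $\underset{w\in W}\Sigma\, \nu(ws)$.

\end{itemize}

\medskip

Let $\Sigma$ be the set of all other places outside $S$ that split completely in $\wt E$. Let $\BT$ and $\BT'$ be the spherical Hecke algebras at $\Sigma$ for $F$ and $E$. Convolution of the $d$ factors defines a surjection $\mathsf b:\BT'\to \BT$.

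\medskip

On both sides we fix the level given by the kernels of the Rodier characters at $S$, the Iwahori subgroups at $v_*$, and the maximal compact subgroups elsewhere. Cusp forms of a given level form a finite-dimensional semi-simple Hecke module. So by Lemma \ref{l:Eis} there exists $h\in \BT'$ such that $h$ and $\mathsf b(h)$ act on compactly supported functions as the projectors onto the cusp forms with the eigenvalues of $\sigma_E$ and $\sigma$ at $\Sigma$. Set
$$f:=\varepsilon_m\otimes f_\nu\otimes \mathsf b(h),\qquad f':=\varepsilon'_m\otimes (f_\nu\otimes \varepsilon_I\otimes\dots\otimes \varepsilon_I)\otimes h,$$
with units at the remaining places. Define $f_+$ and $f'_+$ in the same way, using the absolute values of $\varepsilon_m$, $\varepsilon'_m$ and $h$. They dominate $f$ and $f'$.

\sssec{The choice of $\nu$}

For a proper standard parabolic $P$, let $2\rho_P$ be the sum of the roots in its unipotent radical. Choose a strictly dominant $\nu_0$ such that $\langle w(2\rho_P),\nu_0\rangle\neq 0$ for all $P$ and $w$, and take $\nu=a\cdot\nu_0$ with $a$ large. By the Vandermonde determinant, we can arrange that $\Tr(f_\nu,\pi_*)\neq 0$.

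\medskip

We claim that no $\gamma\in P(F)$ has a $G(\BA)$-conjugate in the support of $f_+$. Indeed, $2\rho_P(\gamma)\in F^\times$ is an eigenvalue of $\gamma$ on an exterior power of $\fg$. Away from $v_*$, its divisor is bounded independently of $a$. At $v_*$, its valuation is $a\cdot \langle w(2\rho_P),\nu_0\rangle$ for some $w$. For $a$ large this contradicts the product formula.

\medskip

By reduction theory, it follows that the function $g\mapsto \underset{\gamma\in G(F)}\Sigma\, f_+(g^{-1}\gamma g)$ has compact support on $G(F)\backslash G(\BA)$.

\sssec{The geometric sides}

The operators $f$ and $f'\circ \theta$ have finite rank on compactly supported functions, so their traces are the integrals of their kernels over the diagonal. Only strongly regular elements contribute. Unfolding, and using the Hasse principle for the non-effective terms, we obtain
\begin{align*}
\Tr(f)&=\underset{x\in \CC_F}\Sigma\, \on{vol}(T_\gamma(F)\backslash T_\gamma(\BA))\cdot \on{O}_x(f),\\
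\Tr(f'\circ \theta)&=\underset{c\in \CC'_F}\Sigma\, \on{vol}(T_\gamma(F)\backslash T_\gamma(\BA))\cdot \on{TO}_c(f').
\end{align*}

Write $h$ as a sum of pure tensors, and apply Proposition \ref{p:match}. If a term in either sum is non-zero, then $\gamma$ has an $n^2$-root at every place. By Lemma \ref{l:roots}(b), the bijection $\Sh$ is defined on this term over $F$. So $\Sh$ identifies the two sums term by term.

\medskip

To justify the unfolding, apply the same argument first to $f_+$ and $f'_+$. For them all terms are non-negative, and we have seen that the first integral is finite. We conclude that
\begin{equation} \label{e:traces}
\Tr(f)=\Tr(f'\circ \theta).
\end{equation}

\sssec{The spectral sides}

Let $\sigma'$ be a parameter with the same Frobenius classes as $\sigma$ at $\Sigma$. By Sect. \ref{sss:full}, after conjugation we have $\sigma'_{\wt E}=\sigma_{\wt E}$. Hence $\sigma'=\sigma\otimes \eta$ for some $\eta:\Gal(\wt E/F)\to Z(\cG)$.

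\medskip

The character $\omega_\eta$ is unramified outside $S$, trivial at $v_*$, and trivial on pro-$p$ subgroups. So all of these twists contribute equally. Further, by Sect. \ref{sss:LG}, a constituent of $\CA(\sigma)$ with $I$-invariants has component $\pi_*$ at $v_*$. Therefore
$$\Tr(f)=|\Hom(\Gal(\wt E/F),Z(\cG))|\cdot \Tr(f_\nu,\pi_*)\cdot \dim(V_m).$$

Over $E$, the twists are by characters of $\Gal(\wt E/E)$. They are $\theta$-invariant, because $\wt E/F$ is abelian. The relevant subspace of $\CA(\sigma_E)$ is $V'_m\otimes (\pi_*^I)^{\otimes d}$, on which $\theta$ acts by $\theta$ tensored with the cyclic permutation. Therefore
$$\Tr(f'\circ \theta)=|\Hom(\Gal(\wt E/E),Z(\cG))|\cdot \Tr(f_\nu,\pi_*)\cdot \Tr(\theta,V'_m).$$

The two Galois groups are cyclic, and their orders differ by a factor of $d$. Both orders are divisible by the $d$-part of $n$, and $n$ annihilates $Z(\cG)$. So the two groups of homomorphisms have the same order, and \eqref{e:traces} gives \eqref{e:key}.

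\qed[Theorem \ref{t:BC}]

\ssec{Consequences}

\sssec{}

By a \emph{liftable tower} we mean an extension that is a finite succession of liftable ones. Extensions of the field of constants are examples.

\begin{lem} \label{l:tower}
Let $S$ be a finite set of places, let $v_0\notin S$, and let $L_v/F_v$ be finite Galois extensions for $v\in S$. There exists a liftable tower $F'/F$ in which $v_0$ splits completely, such that $F'_w\supset L_v$ for all $w$ above $v\in S$.
\end{lem}

\begin{proof}

We first show that $L_v$ is contained in a local liftable tower. Let $e$ be its tame ramification index. Start with an unramified extension that contains the residue field of $L_v$ and the roots of unity of order $en^2$. Over it, the tame part of $L_v$ is a succession of Kummer extensions, which are liftable. The remaining steps have degree $p$, and are liftable because $p\nmid n$.

\medskip

By the Grunwald-Wang theorem, which has no special case for function fields, finitely many local characters with values in $\BZ/dn^2$ always come from a global one. Treat the places $v\in S$ one after another. For a given $v$, globalize its tower step by step, simultaneously at all the places above $v$, keeping the places above $v_0$ and above the rest of $S$ split.

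\end{proof}

\begin{cor} \label{c:finite}
Let $G$ be adjoint, and let $\sigma$ be a full parameter for which all inertia groups have finite image. Then $\mult(\sigma)\leq 1$.
\end{cor}

\begin{proof}

By Theorem \ref{t:BC} and Lemma \ref{l:tower}, we can assume that $\sigma$ is unramified and $q>5$. Let $\pi\subset \CA(\sigma)$ be generic. By Proposition \ref{p:Iw}, each $\pi_v$ is a constituent of a tempered unramified principal series. For a group with connected center these are irreducible. So $\pi$ is spherical everywhere, and Theorem \ref{t:unram}(a) applies.

\end{proof}

\begin{cor} \label{c:adjoint}
It suffices to prove Theorem \ref{t:main} for adjoint groups.
\end{cor}

\begin{proof}

We can assume that $q>5$ and that all inertia groups act unipotently. Then $\sigma$ lifts locally to the dual group of $G_{\on{ad}}$, which covers $\cG$ with a finite kernel $Z'$. By Poitou-Tate duality and the Grunwald-Wang theorem, $H^2(F,Z')$ satisfies the Hasse principle. So there is a global lift $\wt\sigma$, which is full.

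\medskip

Let $\CA(\sigma)_0\subset \CA(\sigma)$ be the part with trivial central character. By Proposition \ref{p:Iw}, it contains all the generic constituents.

\medskip

Let $H\subset G_{\on{ad}}(\BA)$ be the subgroup generated by $G_{\on{ad}}(F)$ and the image of $G(\BA)$. The quotient $D=G_{\on{ad}}(\BA)/H$ is compact and abelian, and its characters are the $\omega_\eta$ for $\eta:\Gamma_F\to Z'$. By Grunwald-Wang again,
$$G_{\on{ad}}(F)\backslash H=G(F)Z_G(\BA)\backslash G(\BA).$$
So the space of cusp forms on $G_{\on{ad}}$ is induced from the representation of $H$ on the cusp forms on $G$ with trivial central character. Comparing Satake parameters, we obtain
$$\on{Ind}_H^{G_{\on{ad}}(\BA)}(\CA(\sigma)_0)=\underset{\eta}\oplus\, \omega_\eta\cdot \CA(\wt\sigma)=C^\infty(D)\otimes \CA(\wt\sigma).$$

Take the fiber at $1\in D$. We see that restriction of functions is an isomorphism $\CA(\wt\sigma)\to \CA(\sigma)_0$. It is $N(\BA)$-equivariant, so $\mult(\sigma)=\mult(\wt\sigma)$ by \eqref{e:mult}.

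\end{proof}

\section{Unipotent monodromy} \label{s:unip}

In this section $G$ is adjoint. We finish the proof of Theorem \ref{t:main} by comparing $\sigma$ with congruent parameters that have finite local monodromy.

\ssec{The set-up}

\sssec{}

First extend the constants so that $q>5$. By Sect. \ref{sss:full}, we can then assume that $\ell$ is as large as we wish, that $q\not\equiv 1 \bmod \ell$, and that $\sigma$ has image $\cG(\BZ_\ell)$. This group is perfect, so the image does not change in a liftable tower.

\medskip

Let $\CO$ be the ring of integers in a large finite extension of $\mathbb Q_\ell$, with uniformizer $\lambda$ and residue field $\mathsf k$. Let $\ol\sigma$ be the reduction of $\sigma$. Apply Lemma \ref{l:tower} with a place $v_0$ such that $q_{v_0}\not\equiv 1\bmod \ell$; this preserves the condition on $q$. By Theorem \ref{t:BC}, we can assume that $\sigma$ is unramified outside a finite set $S$, and that for $v\in S$:

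\begin{itemize}

\item The inertia group at $v$ acts unipotently;

\item $\ol\sigma$ is trivial on $\Gamma_{F_v}$;

\item $q_v^{1/2}\equiv 1\bmod \lambda$.

\end{itemize}

\sssec{} \label{sss:lifts}

Note that every lift of $\ol\sigma$ to characteristic $0$ is full. Indeed, the simple factors of $\cg$ are irreducible and pairwise distinct Galois representations, so the Lie algebra of the Zariski closure is a sum of some of them. If one were missing, the image in the corresponding factor of $\cG$ would be finite. For large $\ell$ this contradicts Jordan's theorem.

\medskip

Choose a place $v_1\notin S$ with $q_{v_1}\not\equiv 1\bmod \ell$ and $\ol\sigma(\Frob_{v_1})=1$. Then $H^2(F_{v_1},\Ad(\ol\sigma))=0$, and every lift of $\ol\sigma$ is unramified at $v_1$.

\ssec{Components of the space of local parameters}

\sssec{}

We treat all places of $S$ at once. Let $\bG:=\cG^S$, viewed as a group over $\CO$, with Lie algebra $\bg$, maximal torus $\bT$, Weyl group $\bW$ and set of simple roots $\Delta$. From now on, the symbol $q$ in formulas on $\bG$ means $q_v$ in the factor indexed by $v$. Set
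$$\CY:=\{(\Phi,u)\in \bG\times \bG\,|\, \Phi u\Phi^{-1}=u^q\}.$$

The scheme $\CY$ is flat over $\CO$ of relative dimension $\dim(\bG)$, see \cite{DHKM}. Let $o$ be the point $(1,1)$ of its special fiber. Fix Frobenius elements and generators of tame inertia. Then the completed local ring $R_S$ at $o$ classifies lifts of $\ol\sigma$ at the places of $S$.

\sssec{}

For $J\subset \Delta$, let $P_J=L_JU_J$ be the standard parabolic of $\bG$. Choose $\zeta_J\in Z(L_J)^0(\CO)$ with $\zeta_J^\ell=1$, whose centralizer in characteristic $0$ is $L_J$. In particular, $\zeta_\Delta=1$.

\medskip

Choose a representative $e$ of each nilpotent orbit in $\on{Lie}(L_J)$, and complete it to an $\mathfrak{sl}_2$-triple. We arrange that the corresponding cocharacter $h_e$ takes values in $\bT$, and that a maximal torus $T_e$ of the centralizer of the triple in $L_J$ lies in $\bT$. As $\ell$ is large, we can assume that:

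\begin{itemize}

\item These data are defined over $\CO$, and the centralizers are smooth, with component groups of order prime to $\ell$;

\item The orbits are smooth and pairwise disjoint over $\CO$, with the same closure relations in both fibers.

\end{itemize}

Set $s_e:=h_e(q^{1/2})$. Let $\CZ(\zeta_J,e)\subset \CY$ be the closure of the image of
\begin{equation} \label{e:param}
\bG\times T_e\to \CY,\qquad (g,z)\mapsto \Ad(g)(s_ez,\,\zeta_J\exp(e)).
\end{equation}

For a cycle $Z$ on $\CY$ that is flat over $\CO$, let $\red(Z)$ denote its intersection with the special fiber, pulled back to $\Spec(R_S/\lambda)$.

\begin{lem} \label{l:comp} \hfill

\smallskip

\noindent{\em(a)} The $\CZ(\zeta_J,e)$ are irreducible components of $\CY$. Every closed point of $\Spec(R_S[1/\ell])$ at which the semi-simple part of $u$ is conjugate to $\zeta_J$ lies on one of them.

\smallskip

\noindent{\em(b)} The completion of $\CZ(\zeta_J,e)$ at $o$ is irreducible.

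\smallskip

\noindent{\em(c)} The cycles $\red(\CZ(1,e))$ are linearly independent.
\end{lem}

\begin{proof}

(a) Conjugate so that $u=\zeta_J\exp(e)$. Then $\Phi\in s_eZ_e$, where $Z_e$ is the centralizer of $e$ in $L_J$. Consider $(\Phi,q^{1/2})$ as an element of $Z_e\rtimes \BG_m^S$. Its $\ell^a$-th powers tend to $1$, so it lies in the identity component. Thus, $\Phi\in s_eZ^0_e$.

\medskip

For generic $z\in T_e$, the fixed space of $\Ad(s_ez)$ in $\on{Lie}(Z_e)$ is $\on{Lie}(T_e)$. Hence the conjugates of $s_eT_e$ are dense in $s_eZ_e^0$. This proves the second assertion, and shows that $\CZ(\zeta_J,e)$ has relative dimension $\dim(\bG)$.

\medskip

(b) Let $\CZ'$ be the normalization of $\CZ(\zeta_J,e)$. Scaling $e$ to zero shows that $o$ lies on $\CZ(\zeta_J,e)$. By excellence, it suffices to show that $\CZ'$ has only one geometric point above $o$. These points are fixed by $\bG$, so they have distinct images in $\CZ'/\!/\bG$, see \cite{Se}.

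\medskip

The map \eqref{e:param} lifts to $\CZ'$ and gives a dominant map $T_e\to \CZ'/\!/\bG$. This map is finite, because its composition with the map to $\bT/\bW$ defined by $\Phi$ is finite. So it is surjective. However, $z=1$ is the only point of the special fiber of $T_e$ above $1\in \bT/\bW$.

\medskip

(c) The part of $\CY$ where $\log(u)$ lies in the orbit of $e$ is smooth over $\CO$. Hence the special fiber of $\CZ(1,e)$ contains the closure of $\Ad(\bG)(Z_e^0\times \{\exp(e)\})$, taken over $\mathsf k$. This closure is a component of the special fiber of $\CY$, and it passes through $o$. It is not contained in $\CZ(1,e')$ for $e'\neq e$ unless the orbit of $e'$ has larger dimension. So the cycles are related to these components by a triangular matrix with non-zero diagonal.

\end{proof}

\sssec{}

For a nilpotent $e\in \bg$ in characteristic $0$, let $\CP_{J,e}$ be the variety of parabolics of type $J$ whose nilpotent radical contains $e$. Write $\on{Eu}$ for the topological Euler characteristic. We claim:

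\begin{prop} \label{p:cycles}
$\red(\CZ(\zeta_J,0))=\underset{e}\Sigma\, \on{Eu}(\CP_{J,e})\cdot \red(\CZ(1,e))$.
\end{prop}

\begin{proof}

For $\zeta\in \{1,\zeta_J\}$, consider the two maps
$$P_J\times \zeta U_J\rightrightarrows \zeta U_J,\qquad (\Phi,u)\mapsto \Phi u\Phi^{-1}\ \text{ and }\ u^q.$$
Let $\CX_\zeta$ be obtained from their derived equalizer by induction from $P_J$ to $\bG$. It is quasi-smooth over $\CO$ and proper over $\bG\times \bG$. The direct image $\CK_\zeta$ of its structure sheaf is a bounded coherent complex, supported on $\CY$.

\medskip

Since $\zeta_J\equiv 1 \bmod \lambda$, the two complexes have the same derived reduction modulo $\lambda$. Hence their top-dimensional cycles have the same image under $\red$. We compute these cycles in characteristic $0$.

\medskip

For $\zeta=\zeta_J$, the variety $\zeta U_J$ is the $P_J$-conjugacy class of $\zeta$, and $u^q=u$ on it. So $\CX_\zeta=\bG\overset{L_J}\times (L_J\times \{\zeta\})$, and the cycle is $\CZ(\zeta_J,0)$.

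\medskip

For $\zeta=1$, pass to logarithms. Then $\CX_1$ is the derived scheme of pairs consisting of $\Phi$ and a point of $T^*(\bG/P_J)$ fixed by $a:=q^{-1}\cdot\Phi$. It maps to the similarly defined scheme $\CY'$ for $\bg$.

\medskip

Take $y=(s_ez,e)\in \CY'$ with $z\in T_e$ generic. The fixed space $\bg^a$ is the weight $2$ space of $h_e$ in the centralizer of $T_e$. By $\mathfrak{sl}_2$-theory, $[\bg^\Phi,e]=\bg^a$. Hence $\CY'$ is smooth at $y$, and the orbit of $e$ under the centralizer of $\Phi$ is open in $\bg^a$. The first fact shows that the multiplicity of $\CK_1$ along $\CZ(1,e)$ is the Euler characteristic of the structure sheaf of the derived fiber of $\CX_1$ over $y$. The second shows that
$$(T^*(\bG/P_J))^a\to \bg^a$$
is smooth over $e$. Its fiber there is the smooth projective variety $Z:=(\CP_{J,e})^\Phi$.

\medskip

The derived fixed locus of a semi-simple automorphism of a smooth variety is the derived loop space of its usual fixed locus. So our derived fiber is the loop space of $Z$, and the multiplicity equals
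$$\underset{i,j}\Sigma\, (-1)^{i+j}\dim H^j(Z,\Omega_Z^i)=\on{Eu}(Z).$$
Finally, $\Phi$ lies in a torus that acts on $\CP_{J,e}$, so $\on{Eu}(Z)=\on{Eu}(\CP_{J,e})$.

\end{proof}

\ssec{Patching}

\sssec{}

For $J\subset \Delta$, let $K_J\subset \underset{v\in S}\Pi\, G(O_v)$ be the standard parahoric subgroup. By class field theory, an element $\zeta\in \{1,\zeta_J\}$ defines a character $\chi_\zeta$ of the reductive quotient of $K_J$, of order dividing $\ell$.

\medskip

Consider the $\CO$-valued cusp forms that transform under $K_J$ by $\chi_\zeta$, are invariant under the pro-$p$ Iwahori subgroup at $v_1$, and are spherical elsewhere. Excursion operators preserve this lattice \cite[Sect. 13]{VLaf}. Let $M(J,\zeta)$ be its localization at the maximal ideal attached to $\ol\sigma$.

\medskip

The universal deformation ring $R^{\on{univ}}$ of $\ol\sigma$, for ramification in $S$, acts on $M(J,\zeta)$, see \cite[Sects. 4 and 8]{BHKT}. The fiber at a characteristic $0$ point $\sigma'$ is the space of vectors of the given type in $\CA(\sigma')$.

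\sssec{} \label{sss:proj}

By Lemma \ref{l:Eis}, the localization of the space of cusp forms at the Hecke eigenvalues of $\ol\sigma$ equals that of the space of all compactly supported functions. Thanks to the level at $v_1$, the automorphism groups of the points of the automorphic quotient are $p$-groups. Therefore, if we pass to a normal subgroup of the level, the localized module is projective over the group algebra of the finite quotient. In particular, taking invariants commutes with reduction modulo $\lambda$.

\medskip

Since $q_v\equiv 1$, the Iwahori-Hecke algebra at $S$ reduces to $\mathsf k[X^*(\bT)\rtimes \bW]$. Since $\chi_\zeta\equiv 1$, we obtain
\begin{equation} \label{e:congr}
M(J,\zeta)/\lambda\simeq (M(\emptyset,1)/\lambda)^{\bW_J}.
\end{equation}

\begin{prop} \label{p:patch}
There exist a power series ring $R_\infty$ over $R_S$, a homomorphism $\CO[\![y_1,\dots,y_a]\!]\to R_\infty$ between rings of the same dimension, and $R_\infty$-modules $M_\infty(J,\zeta)$, such that:

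\smallskip

\noindent{\em(a)} $M_\infty(J,\zeta)$ is finite and free over $\CO[\![y_1,\dots,y_a]\!]$. Its quotient by $(y_1,\dots,y_a)$ is $M(J,\zeta)$, on which $R_\infty$ acts through a surjection of $R_S$-algebras onto $R^{\on{univ}}$.

\smallskip

\noindent{\em(b)} The Hecke operators at $S$ act $R_\infty$-linearly on $M_\infty(J,\zeta)$, and \eqref{e:congr} holds for these modules. A relation between Hecke operators and elements of $R_S$ that is valid on all cusp forms of type $(K_J,\chi_\zeta)$ with parameter lifting $\ol\sigma$ is valid on $M_\infty(J,\zeta)$.
\end{prop}

\begin{proof}

This is the Taylor-Wiles construction of \cite[Sect. 8]{BHKT}, with framings at $S$. We check its hypotheses. Let $r$ be the rank of $G$.

\medskip

The image of $\Gamma_{F(\mu_\ell)}$ under $\ol\sigma$ is $\cG(\BF_\ell)$, which for large $\ell$ is abundant in the sense of \cite[Sect. 5]{BHKT}. So there are sets of places $Q_i$, $i\geq 1$, disjoint from $S\cup\{v_1\}$ and of a fixed cardinality $c$, with the following properties. For $v\in Q_i$ we have $q_v\equiv 1\bmod \ell^i$, and $\ol\sigma(\Frob_v)$ is regular semi-simple. No non-zero class in $H^1(F,\Ad(\ol\sigma)(1))$ that is unramified outside $S$ vanishes at all places of $Q_i$.

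\medskip

Consider deformations that are unramified outside $S\cup Q_i$ and framed at $S$. The dual Selmer group vanishes. By the Greenberg-Wiles formula, the number of generators of this deformation ring over $R_S$ is
$$\underset{v\in Q_i}\Sigma\, \left(\dim H^1(F_v,\Ad(\ol\sigma))-\dim H^0(F_v,\Ad(\ol\sigma))\right)=rc.$$
We let $R_\infty$ be the power series ring in $rc$ variables.

\medskip

Let $D_i$ be the $\ell$-part of $\prod_{v\in Q_i}T(\BF_{q_v})$; it has $rc$ generators. Impose at $Q_i$ the level given by the kernel of the map from the Iwahori subgroup to $D_i$, and localize at chosen diagonalizations of the elements $\ol\sigma(\Frob_v)$. By Sect. \ref{sss:proj}, the resulting module is free over $\CO[D_i]$ and satisfies \eqref{e:congr}. Its coinvariants are $M(J,\zeta)$, and $D_i$ acts through the inertia groups at $Q_i$. These last two assertions are local at $Q_i$, and are proved in \cite[Sects. 7 and 8]{BHKT}.

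\medskip

The framings add $\dim(\bG)$ variables, so $a=\dim(\bG)+rc=\dim(R_\infty)-1$. Now patch simultaneously the finitely many modules, the Hecke actions at $S$, and the isomorphisms \eqref{e:congr}. The relations in (b) hold at each level $Q_i$, since the modules are torsion-free, and so they hold in the limit.

\end{proof}

\sssec{} \label{sss:CM}

By (a), $M_\infty(J,\zeta)$ is either zero or a maximal Cohen-Macaulay module, and it is flat over $\CO$. By Sect. \ref{sss:LG}, the semi-simple part of $u$ is conjugate to $\zeta$ on its support. So by Lemma \ref{l:comp}, its cycle is a linear combination of the pullbacks of the $\CZ(\zeta,e)$.

\medskip

Let $\sigma'$ be a characteristic $0$ point of $R^{\on{univ}}$. By Sects. \ref{sss:pure} and \ref{sss:lifts}, it is a regular point of $R_\infty$, and hence $M_\infty(J,\zeta)$ is free near it. Thus, the multiplicity of $M_\infty(J,\zeta)$ along the unique component through $\sigma'$ equals the dimension of the space of vectors of the given type in $\CA(\sigma')$.

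\ssec{Control of the monodromy operator}

\sssec{}

The compatibility in Sect. \ref{sss:LG} does not see the nilpotent element $e$. The next lemma makes up for this. Its last step is modeled on the parahoric argument of \cite{Th}.

\begin{lem} \label{l:spherical}
If $\CZ(\zeta_J,e)$ occurs in the cycle of $M_\infty(J,\zeta_J)$, then $e=0$ and $M(\Delta,1)\neq 0$.
\end{lem}

\begin{proof}

Choose a dominant $\mu\in X^*(\bT)$ with stabilizer $\bW_J$; it is a character of $L_J$. Let $\mathsf U$ be the double coset operator $[K_J\mu(\varpi)K_J]$. Under \eqref{e:congr}, it reduces to the action of $\mu\in \mathsf k[X^*(\bT)\rtimes \bW]$.

\medskip

On vectors of type $(K_J,\chi_{\zeta_J})$, the operator $\mathsf U$ acts through the central character of the Jacquet module for the Levi of type $J$. By Sect. \ref{sss:LG}, it acts by $\mu(\Phi)$ times a power of $q^{1/2}$. Here we conjugate the semi-simple part of $u$ to $\zeta_J$, so that $\Phi\in L_J$. Note that $\mu(\Phi)$ is a regular function on the corresponding closed subvariety of $\CY[1/\ell]$. So this relation holds on $M_\infty(J,\zeta_J)[1/\ell]$.

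\medskip

Let $\CO'$ be the completed local ring of $T_e\times \mathbb A^1$ at the point $(1,0)$ of the special fiber. Consider the homomorphism $R_\infty\to \CO'$ given by
$$(\Phi,u)=(s_ez,\,\zeta_J\exp(te)),$$
with the additional variables sent to $0$. It lands in $\CZ(\zeta_J,e)$. By Lemma \ref{l:comp}(b), the pullback of $M_\infty(J,\zeta_J)$ to $\CO'$ has full support. So does its quotient by $\mathsf U$ minus the above eigenvalue.

\medskip

Now take fibers at the generic point $\eta$ of $\Spec(\CO'/\lambda)$. Let $V$ be the fiber of $M_\infty(\emptyset,1)$, and let $s\in T_e$ be the value of $\Phi$ at $\eta$. We have shown that $\mu(s)$ is an eigenvalue of $\mu$ on $V^{\bW_J}$. The center of the Iwahori-Hecke algebra acts through $\Phi$, so
$$V=\underset{s'\in \bW s}\oplus\, V_{s'}$$
is a sum of generalized eigenspaces for $X^*(\bT)$.

\medskip

Suppose that $\mu(ws)=\mu(s)$. Since $s$ is generic in $T_e\supset Z(L_J)^0$, the weight $w^{-1}\mu-\mu$ lies in the rational span of $J$. So it is orthogonal to $\mu$. As $w^{-1}\mu$ and $\mu$ have the same length, they are equal, i.e., $w\in \bW_J$.

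\medskip

Hence the stabilizer $\bW_s$ is contained in $\bW_J$, and the generalized $\mu(s)$-eigenspace in $V^{\bW_J}$ is isomorphic to $(V_s)^{\bW_s}$. The latter is also isomorphic to $V^{\bW}$. Therefore $V^{\bW}\neq 0$.

\medskip

By \eqref{e:congr}, this means that $\eta$ lies in the support of $M_\infty(\Delta,1)$. In particular, $M(\Delta,1)\neq 0$. Forms that are spherical at $S$ have parameters that are unramified at $S$, so $u=1$ on this support. Hence $e=0$.

\end{proof}

\ssec{End of the proof of Theorem \ref{t:main}}

\sssec{}

By Proposition \ref{p:Iw}, a generic constituent of $\CA(\sigma)$ has Iwahori invariants at $S$. As in the proof of Corollary \ref{c:finite}, it is spherical outside $S$. So if $M(\emptyset,1)=0$, then $\mult(\sigma)=0$.

\medskip

We assume that $M(\emptyset,1)\neq 0$ and prove that $\mult(\sigma)=1$. This will establish the inequality $\mult(\sigma)\leq 1$ in all cases.

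\sssec{}

By \eqref{e:congr}, $M(\emptyset,\zeta_\emptyset)\neq 0$. By Lemma \ref{l:spherical}, $M(\Delta,1)\neq 0$. Using \eqref{e:congr} again, $M(J,\zeta_J)\neq 0$ for every $J$. By the same lemma, the cycle of $M_\infty(J,\zeta_J)$ is a positive multiple of $\CZ(\zeta_J,0)$. We claim that this multiple is $n$.

\medskip

Let $\sigma'$ be a parameter that occurs in $M(J,\zeta_J)$. It is full, and it has finite local monodromy because it lies on $\CZ(\zeta_J,0)$. Let $\pi\subset \CA(\sigma')$ be a constituent with vectors of the given type.

\medskip

The stabilizer of $\chi_{\zeta_J}$ in $\bW$ is $\bW_J$. So induction from the Levi of type $J$ is an equivalence onto the Bernstein block of $\pi_S$, see \cite{Roc}. This Levi has connected center, and $\sigma'$ is tempered at $S$. Hence $\pi_S$ is an irreducible principal series. It is generic, and its space of vectors of type $(K_J,\chi_{\zeta_J})$ is a line.

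\medskip

Outside $S$, the components of $\pi$ are irreducible unramified principal series. In particular, the place $v_1$ contributes a space of dimension $n$. Thus, $\pi$ is generic and contributes $n$ to the dimension. By Corollary \ref{c:finite}, there is only one such $\pi$, counted with multiplicity. The claim now follows from Sect. \ref{sss:CM}.

\sssec{}

The modules $M_\infty(J,1)$ and $M_\infty(J,\zeta_J)$ are flat over $\CO$ and isomorphic modulo $\lambda$. So their cycles have the same reduction. By Proposition \ref{p:cycles} and Lemma \ref{l:comp}(c), the cycle of $M_\infty(J,1)$ is
$$n\cdot \underset{e}\Sigma\, \on{Eu}(\CP_{J,e})\cdot \CZ(1,e).$$

Let $e$ index the component that passes through $\sigma$. Apply Sect. \ref{sss:CM} and divide by the contribution $n$ of the place $v_1$. We obtain
\begin{equation} \label{e:dim}
\dim \CA(\sigma)^{K_J\times G(O^S)}=\on{Eu}(\CP_{J,e}).
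\end{equation}

\sssec{}

Let $\pi_S$ be an irreducible representation with Iwahori invariants. The sum $\Sigma_J\, (-1)^{|J|}\dim(\pi_S^{K_J})$ is the multiplicity in $\pi_S$ of the Steinberg representation of the reductive quotient of $K_\Delta$. Since $G$ is adjoint, this multiplicity is $1$ if $\pi_S$ is generic and $0$ otherwise, see \cite{BaMo} and \cite{ChSa}. Therefore, by \eqref{e:dim},
$$\mult(\sigma)=\underset{J\subset \Delta}\Sigma\, (-1)^{|J|}\on{Eu}(\CP_{J,e}).$$

Let $H$ be the cohomology of the Springer fiber $\CP_{\emptyset,e}$, with $\bW$ acting trivially on $H^0$. By \cite{BoMa}, $\on{Eu}(\CP_{J,e})$ is the multiplicity in $H$ of the sign character of $\bW_J$, and $H^{\bW}=H^0$ is one-dimensional. Finally, by Solomon's identity,
$$\underset{J\subset \Delta}\Sigma\, (-1)^{|J|}\on{Ind}_{\bW_J}^{\bW}(\on{sign})$$
is the trivial representation. Hence $\mult(\sigma)=\dim(H^{\bW})=1$.

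\sssec{}

It remains to show that $M(\emptyset,1)\neq 0$. The representation $\ol\sigma$ is everywhere unramified. Its everywhere unramified deformation ring is finite and flat over $\CO$ by \cite[Sect. 5]{BHKT}. So it has an everywhere unramified lift to characteristic $0$, which is full by Sect. \ref{sss:lifts}. By Theorem \ref{t:unram}(b), this lift occurs in $M(\Delta,1)\subset M(\emptyset,1)$.

\qed[Theorem \ref{t:main}]

\end{document}
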